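# Beyond the pentagon: quantum dilogarithm identities come from cluster algebras and have no finite basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every period of a cluster algebra yields a quantum dilogarithm identity. We prove the converse: up to the inversion relation, every finite identity between quantum dilogarithms of normalized monomials is a specialization of a cluster identity. It follows that every relation among the corresponding classical birational maps quantizes. We then show that no finite list of identities implies all the others, even if derivations may use arbitrary auxiliary monomials and variables. An explicit 32-term identity in two Weyl pairs does not follow from the pentagon. Finally, Volkov's seven-term identity presents the group of $q$-exponentials of a two-site lattice up to one central relation, but for three or more sites this group is not finitely presented.

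## 1. Introduction

Let
$$E(x)=\prod_{j\ge0}(1+q^{2j+1}x)\in\mathbb Q(q)[[x]].$$
If $uv=q^2vu$, the pentagon identity [FV, FK] reads $E(v)E(u)=E(u)E(qvu)E(v)$. Volkov [Vo] deduced from it a seven-term identity for $s(x)=E(-x)$. He called it "the crucial question" whether this identity is "all we really want to know about the $q$-exponent". We answer two general forms of the question: where do identities for $E$ come from, and do finitely many of them generate the rest?

### 1.1. Identities and consequences

Let $\Lambda=\mathbb Z^{2n}$ with its standard symplectic form. The quantum torus over $\mathbb C(q^{1/d}:d\ge1)$ has basis $X^\alpha$, $\alpha\in\Lambda$, with
$$X^\alpha X^\beta=q^{\langle\alpha,\beta\rangle}X^{\alpha+\beta}.$$
Every lattice with an integral skew form is a saturated sublattice of such a $\Lambda$, so this setting loses no generality.

A *letter* is a symbol $[m]$, where $m=c\,q^rX^\alpha$ with $c\in\mathbb C^*$, $r\in\mathbb Q$ and $\alpha\neq0$. We call $\bar m=\alpha$ its *exponent*. The letter is *normalized* if $r=0$ and $\alpha$ is primitive. Conjugation by $E(m)$ is the automorphism
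$$\operatorname{Ad}[m]:X^\beta\mapsto X^\beta E(q^{2\langle\alpha,\beta\rangle}m)/E(m)$$
of the skew field of fractions of the quantum torus.

A word $w=[m_1]^{\varepsilon_1}\cdots[m_\ell]^{\varepsilon_\ell}$, $\varepsilon_t=\pm1$, is an **identity** if $\operatorname{Ad}w=1$. When the exponents lie in an open half-space, this says exactly that $\prod_tE(m_t)^{\varepsilon_t}=1$ as a formal series, because the form is nondegenerate. The general definition also covers identities involving both $u$ and $u^{-1}$, such as Volkov's. Adding Weyl pairs to $\Lambda$ does not change whether a word is an identity.

The **rank** of a word is the rank of the lattice spanned by its exponents. An identity is a **consequence** of a set of identities if it lies in their normal closure in the free group on all letters, possibly after adding Weyl pairs to $\Lambda$. The commutation and pentagon identities have rank at most $2$. Any finite list of identities, together with all its instances under monomial substitution, has bounded rank.

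At $q=1$, $\operatorname{Ad}[m]$ becomes the automorphism
$$T_m:X^\beta\mapsto X^\beta(1+cX^\alpha)^{\langle\beta,\alpha\rangle}$$
of the commutative field $\mathbb F=\mathbb C(\Lambda)$. We call $w$ a **classical identity** if $T_{m_1}^{\varepsilon_1}\cdots T_{m_\ell}^{\varepsilon_\ell}=1$.

### 1.2. Previous results

Every period of a skew-symmetric cluster algebra gives an identity in normalized letters. This is due to Keller [Ke], building on work of Reineke, Kontsevich–Soibelman and Fock–Goncharov [FG]; see also [KN]. We call these *cluster identities*.

In finite type they follow from the commutation and pentagon identities [KY]. Nakanishi [N2, N3] reduces consistency relations of cluster scattering diagrams to pentagon relations, applied possibly infinitely many times. For the ordinary dilogarithm, the five-term relation generates all functional equations with rational arguments, up to constants (Wojtkowiak in one variable, de Jeu [dJ] in general).

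On the other side, Fomin–Shapiro–Thurston [FST, Remark 9.19] showed that squares and pentagons do not generate all loops in the exchange graph of a twice-punctured closed surface. Kim–Yamazaki [KY] wrote down such loops, of length 32 in genus one. This excludes only derivations that stay inside the given exchange graph. A general derivation may insert $E(m)E(m)^{-1}$ for any monomial $m$ and leave that graph.

For $n=1$, Blanc [Bl] proved Usnich's conjectural finite presentation [Us] of the birational group generated by $SL_2(\mathbb Z)$ and the pentagon map.

### 1.3. New results

**Theorem A.** *For a word $w$ in normalized letters, the following are equivalent.*

(a) *$w$ is an identity.*

(b) *$w$ is a classical identity.*

(c) *The lift of $w$, an explicit mutation sequence defined in §3, closes up.*

(d) *Up to the inversion relation (§2.1), $w$ is obtained from a cluster identity by substituting monomials for its variables.*

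Thus, in every dimension, the group $G$ generated by the normalized $\operatorname{Ad}[m]$ is isomorphic to the group of birational maps generated by the corresponding $T_m$. Some normalization is necessary: $[q^2m][m]^{-1}$ satisfies (b) but not (a).

**Theorem B.** *For every $g\ge1$ there is a formal power series identity of rank $6g$ that is not a consequence of the set of all identities of smaller rank. In particular, no finite list of identities generates all identities.*

*The identity (1) below has rank $4$ and is not a consequence of the identities of rank at most $3$.*

To state (1), take normalized monomials $U_1,\dots,U_4$ with $U_2U_4=U_4U_2$ and
$$U_iU_j=q^2U_jU_i\quad\text{for }(i,j)=(1,2),(1,3),(2,3),(4,1),(4,3).$$
In a symplectic basis of $\mathbb Z^4$, the exponents $e_1,\ f_1,\ f_1-e_1+f_2,\ 2e_2-f_1$ will do. For scalars $s,s',t$ put
$$R(s,s')=E(sU_4)E(s'U_4)^{-1},\qquad K(s,s';t)=L(s,t)L(s',t)^{-1},$$
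where $L(s,t)=E(sU_1)E(sU_2)E(stU_3)$. Let $\lambda,\mu\in\mathbb C^*$ be multiplicatively independent, and put $\nu=\lambda\mu$, $\kappa=\lambda\mu^2$. Then
$$
\begin{aligned}
&R(1,\mu^{-1})\,K(\mu,\nu^{-1};\mu)\,R(\mu^{-1},\kappa^{-1})\,K(1,\lambda^{-1};\kappa)\\
&\qquad=K(1,\lambda^{-1};1)\,R(1,\nu^{-1})\,K(\mu,\nu^{-1};\nu)\,R(\nu^{-1},\kappa^{-1}).
\end{aligned}\tag{1}
$$

Theorem B concerns finite derivations using integer powers of $E$ with the fixed base $q$. It makes no claim about the calculus of [N2, N3], which also allows fractional powers and changes of base.

Volkov's lattice free field has generators $w_1,\dots,w_N$ with $w_iw_{i+1}=q^2w_{i+1}w_i$, all other pairs commuting. Let $\Gamma_N$ be the group generated by the conjugations $s_i^\pm$ by $s(w_i^{\pm1})$, $1\le i\le N$. For odd $N$ we let it act on a lattice with one more site, so that the form is unimodular.

**Theorem C.** *The group $\Gamma_2$ is presented by Volkov's four seven-term relations, his two commutation relations, and the central relation $(s_1^+s_1^-s_2^+s_2^-)^6=1$. For $N\ge3$, no finitely presented subgroup of $G$ contains $\Gamma_N$. In particular, $\Gamma_N$ is not finitely presented.*

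**Method.** We use an infinite quiver with an ordered stack of vertices for each primitive monomial. A letter mutates the top vertex of one stack and moves it onto the opposite stack. Tracking divisors shows that every classical identity becomes a period. Projecting these periods to a fixed subquiver then gives an obstruction that applies to all derivations.

The stacks are suggested by the description of cluster varieties as blow-ups [GHK]. Usnich [Us, §4.4] already considered a seed indexed by vectors of $\mathbb Z^2$, and tracking contracted divisors is in the spirit of [LS]. The projection is due to Muller [Mu] and Cao–Li [CL].

## 2. Preliminaries

### 2.1. Monomials and inversion

Let $M=\{cX^\alpha:c\in\mathbb C^*,\ \alpha\in\Lambda\}$, with the commutative product $cX^\alpha\cdot c'X^\beta=cc'X^{\alpha+\beta}$. From now on, products of monomials are taken in $M$. Write $\langle m,z\rangle=\langle\bar m,\bar z\rangle$, and let $P\subset M$ consist of the monomials with primitive exponent.

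Let $\mathrm{Aff}$ be the group of automorphisms of $M$ that fix $\mathbb C^*$ pointwise and preserve the pairing. It acts on both the classical and the quantum torus. For $m\in P$ it contains
$$\theta_m=\theta_{m^{-1}}:z\mapsto z\,m^{\langle z,m\rangle}.$$
We have $\operatorname{Ad}([m][m^{-1}])=\theta_m$ and $T_mT_{m^{-1}}=\theta_m$. It suffices to check this on $z$ with $\langle m,z\rangle\in\{0,1\}$, where it follows from $(1+q^{-1}m^{-1})/(1+qm)=q^{-1}m^{-1}$.

Let $\mathcal F$ be the free group on the normalized letters. Equality *up to the inversion relation* means equality in
$$\mathcal G=(\mathcal F\rtimes\mathrm{Aff})\big/\big([m][m^{-1}]=\theta_m,\ m\in P\big).$$
Both the quantum and the classical action factor through $\mathcal G$.

### 2.2. Specialization

**Lemma 1.** *Every identity is a classical identity. If the scalars in an identity contain powers of an additional central indeterminate $h$, it remains an identity at $h=1$.*

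*Proof.* Let $\varpi$ be $q^{1/d}-1$ for a suitable $d$, or $h-1$. Work with Laurent polynomial coefficients in this parameter. The quotient of the quantum torus by $\varpi$ is an Ore domain. Hence the $\varpi$-adic valuation extends to the skew field, and its residue field is the fraction field of that quotient.

Each $\operatorname{Ad}[m]^{\pm1}$ sends the $X^\beta$ to units of the valuation ring, with residues given by the specialized formula. That formula defines an automorphism of the residue field. So $\operatorname{Ad}[m]^{\pm1}$ preserves the valuation and induces this automorphism. ∎

For primitive $\beta$ and $d\ge1$, factor $1+cx^d=\prod_{j=1}^d(1+\zeta_jx)$, in any fixed order, and set
$$\rho[c\,q^rX^{d\beta}]=\prod_j[\zeta_jX^\beta]^d.$$
Both sides have the same classical action. Thus $\rho$ retracts the free group on all letters onto $\mathcal F$. By Lemma 1, it sends identities to classical identities, and it does not increase rank.

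### 2.3. Facts about cluster algebras

Let $B=(b_{ij})_{i,j\in I}$ be a finite skew-symmetric integer matrix. We use the cluster algebra with initial variables $x_i$ and principal coefficients $p_i$, in the conventions of [FZ]. Write $[a]_+=\max(a,0)$. The exchange graph $\mathrm{Ex}(B)$ has as vertices the seeds up to relabelling.

Along a mutation sequence $k_1,\dots,k_\ell$, let $x_i(t)$, $b_{ij}(t)$ and $c_i(t)\in\mathbb Z^I$ be the cluster variables, matrix entries and $c$-vectors after $t$ steps. The *$c$-vector of step $t$* is $\gamma_t=c_{k_t}(t-1)$.

**(C1)** [FZ] In any seed put $\hat y_j=p^{c_j}\prod_ix_i^{b_{ij}}$. Mutation at $k$ satisfies
$$x_kx_k'=p^{[-c_k]_+}\prod_ix_i^{[-b_{ik}]_+}\,(1+\hat y_k).\tag{2}$$
Also $\hat y_k'=\hat y_k^{-1}$, and for $i\ne k$ and either sign $\varepsilon$,
$$\hat y_i'=\hat y_i\,\hat y_k^{[\varepsilon b_{ki}]_+}(1+\hat y_k^{\varepsilon})^{-b_{ki}}.\tag{3}$$
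Each cluster variable equals $x^{\mathbf g}F(\hat y(0))$, where $\mathbf g\in\mathbb Z^I$ and $F$ is its $F$-polynomial.

**(C2)** [DWZ] The $c$-vectors of a seed form a basis of $\mathbb Z^I$, and the entries of each have a common sign. If $\eta$ is the sign of $c_k$, then $c_k'=-c_k$ and $c_i'=c_i+[\eta b_{ki}]_+c_k$. Every $F$-polynomial has constant term $1$.

*The $F$-polynomial of a non-initial cluster variable has a nonzero linear term.* Indeed, by [DWZ, Theorem 5.1] it is the generating function of the Euler characteristics of the quiver Grassmannians of a nonzero nilpotent representation. The coefficient of the $j$-th variable is the dimension of the socle at $j$, and the socle is nonzero.

**(C3)** [N1] For a permutation $\pi$ of $I$, the following are equivalent: $x_i(\ell)=x_{\pi(i)}$ for all $i$; $c_i(\ell)=e_{\pi(i)}$ for all $i$; the final seed is the initial seed relabelled by $\pi$. The sequence is then called a *period*.

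**(C4)** [Ke, Theorem 5.6], [KN] For a period, let $\eta_t$ be the sign of $\gamma_t$. If $Y^aY^{a'}=q^{a^TBa'}Y^{a+a'}$, then the cluster identity
$$E(Y^{\eta_1\gamma_1})^{\eta_1}\cdots E(Y^{\eta_\ell\gamma_\ell})^{\eta_\ell}=1$$
holds as a formal series. To obtain this form from [KN], replace $q$ by $q^{-1}$.

### 2.4. Signed mutation of monomials

Let $y_i\in P$, $i\in I$, be any family, with repetitions allowed, and put $b_{ij}=\langle y_i,y_j\rangle$. Given $k\in I$ and a sign $\varepsilon$, set
$$y=y_k,\qquad m=y^\varepsilon,\qquad \tau(z)=z\,y^{[\langle m,z\rangle]_+},\qquad T=T_m^\varepsilon.\tag{4}$$
Thus $T(z)=z(1+m)^{\langle z,y\rangle}$. The map $\tau$ is a bijection of $P$ fixing $y^{\pm1}$.

The *signed mutation* $k^\varepsilon$ replaces $y_k$ by $y^{-1}$ and every other $y_i$ by $\tau(y_i)$. It changes the matrix $(b_{ij})$ by ordinary matrix mutation. We attach to it the letter $[m]^\varepsilon$.

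A signed sequence $k_1^{\varepsilon_1},\dots,k_\ell^{\varepsilon_\ell}$ therefore gives families $y_i(t)$ and a word $w=\prod_t[m_t]^{\varepsilon_t}$. Put
$$\Phi_t=T_{m_1}^{\varepsilon_1}\cdots T_{m_t}^{\varepsilon_t},\qquad \mathbf y^a=\prod_iy_i(0)^{a_i}\quad(a\in\mathbb Z^I).$$

**Lemma 2.**

1. *Under the substitution $p_j\mapsto y_j(0)\prod_ix_i^{-b_{ij}}$, the $x_i(t)$ become nonzero elements of $\mathbb F(x_i:i\in I)$, and $\hat y_i(t)$ becomes $\Phi_t(y_i(t))$.*
2. *Let $\eta_t$ be the sign of $\gamma_t$. Define $g_0=1$ and $g_t=g_{t-1}\theta_{m_t}^{(\varepsilon_t-\eta_t)/2}$. Then $\mathbf y^{c_i(t)}=g_t(y_i(t))$, and in $\mathcal G$*
$$w=[\mathbf y^{\eta_1\gamma_1}]^{\eta_1}\cdots[\mathbf y^{\eta_\ell\gamma_\ell}]^{\eta_\ell}\,g_\ell.$$

*Proof.* Both parts are inductions on $t$.

For (1), the expression $T(\tau(y_i))$ is the right side of (3), evaluated at the family $(y_i)$. Also $1+\Phi_t(y_k(t))\neq0$, so (2) produces a nonzero variable.

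For (2), (C2) says that the $\mathbf y^{c_i(t)}$ evolve by signed mutation with signs $\eta_t$. Signed mutation commutes with $\mathrm{Aff}$. Changing the sign of a step from $\varepsilon$ to $\eta$ applies $\theta_y^{(\varepsilon-\eta)/2}$ to its result. In $\mathcal G$ we have $[y^\varepsilon]^\varepsilon=[y^\eta]^\eta\,\theta_y^{(\varepsilon-\eta)/2}$. These facts give both formulas. ∎

## 3. The lift of a word

Let $V=P\times\mathbb Z_{\ge1}$. We picture $(z,j)$ as level $j$ of the *stack* $z$, with level $1$ on top. Each position initially holds one vertex, named after that position. The bijection $\pi_t:V\to V$ will give the position of each vertex after $t$ letters, so $\pi_0$ is the identity.

Let $w=\prod_t[m_t]^{\varepsilon_t}$ be a normalized word. To read its $t$-th letter $[m]^\varepsilon$, put $y=m^\varepsilon$ and use the notation (4). Let $k_t$ be the vertex currently at $(y,1)$. Move the vertices as follows:
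$$
\begin{aligned}
(y,1)&\mapsto(y^{-1},1), &\qquad (y,j)&\mapsto(y,j-1)\quad(j\ge2),\\
(y^{-1},j)&\mapsto(y^{-1},j+1), & (z,j)&\mapsto(\tau(z),j)\quad(z\ne y^{\pm1}).
\end{aligned}
$$
Let $y_i(t)$ be the stack containing vertex $i$ at time $t$. These monomials change by the signed mutation $k_t^{\varepsilon_t}$. The resulting signed sequence has word $w$, and we call it the **lift** of $w$.

Reading $[m]^\varepsilon[m]^{-\varepsilon}$ mutates one vertex twice and restores every position. So, up to backtracking, the lift depends only on $w\in\mathcal F$.

A finite set $I\subset V$ is *admissible* for $w$ if:

- it contains all the $k_t$;
- it contains $(X^e,1)$ for all $e$ in some basis of $\Lambda$;
- whenever it contains $(z,j)$, it contains $(z,j')$ for all $j'\le j$.

The lift is then a path in $\mathrm{Ex}(B_I)$, where $B_I=(\langle y_i(0),y_j(0)\rangle)_{i,j\in I}$. We say that it **closes up** on $I$ if $\pi_\ell(I)=I$ and $x_i(\ell)=x_{\pi_\ell(i)}$ for all $i\in I$. Condition (c) of Theorem A means that this holds for some admissible $I$.

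**Proposition 3.** *The lift of a normalized classical identity closes up on every admissible set.*

## 4. Proofs of Proposition 3 and Theorem A

### 4.1. Valuations

All valuations are real-valued and trivial on $\mathbb C$. A valuation is *monomial* in given algebraically independent generators of a field if the value of every polynomial is the least value of its terms. Equivalently, the initial forms $\operatorname{in}(\cdot)$ of the generators in the associated graded ring are algebraically independent over $\mathbb C$.

We use three kinds of valuations of $\mathbb F$.

- *Toric* valuations $v_\xi$, for $\xi\in\operatorname{Hom}(\Lambda,\mathbb R)$. They are monomial in the torus coordinates, with $v_\xi(z)=\xi(\bar z)$.
- *Interior* valuations $\operatorname{ord}_f$, for $f$ an irreducible Laurent polynomial.
- Valuations $v_{z,j}$, for $z\in P$ and $j\in\mathbb Z$. Complete $z$ to a basis $z,z_2,\dots,z_{2n}$ of $M/\mathbb C^*$. Then $v_{z,j}$ is monomial in $1+z,z_2,\dots,z_{2n}$, with
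$$v_{z,j}(1+z)=1,\qquad v_{z,j}(z')=j\langle z,z'\rangle\quad(z'\in M).$$

Since $\operatorname{in}(z)=-1$, the valuation $v_{z,j}$ does not depend on the chosen basis. We have $v_{z,0}=\operatorname{ord}_{1+z}$ and $v_{z,-j}=v_{z^{-1},j}$. For $g\in\mathrm{Aff}$ we have $v_{z,j}\circ g=v_{g^{-1}z,j}$. The $v_{z,j}$ with $j\ge1$ are pairwise distinct and are not interior.

**Lemma 4.** *In the notation (4):*

1. *If $v$ is toric, so is $v\circ T$, and $v(1+y)=\min(0,v(y))$.*
2. *If $v\ne\operatorname{ord}_{1+y}$ is interior, so is $v\circ T$, and $v(1+y)=0$.*
3. *$v_{y,j}\circ T=v_{y,j-1}$ for all $j\in\mathbb Z$.*
4. *If $j\ge1$ and $z\ne y^{\pm1}$, then $v_{z,j}\circ T=v_{\tau(z),j}$ and $v_{z,j}(1+y)=\min(0,j\langle z,y\rangle)$.*

*Proof.* For (1) and (3), take a basis beginning with $y$. The map $T$ fixes $y$ and multiplies the other basis elements by powers of $1+m$. This preserves algebraic independence of the relevant initial forms. In (3), the new value on $z'\in M$ is
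$$j\langle y,z'\rangle+\langle z',y\rangle=(j-1)\langle y,z'\rangle.$$

Part (2) holds because $T$ is an automorphism of $\mathbb C[\Lambda][(1+y)^{-1}]$.

For (4), put $v=v_{z,j}$ and consider three cases.

*Case $\langle z,m\rangle>0$.* Here $\tau(z)=z$ and $v(m)\ge1$, so $\operatorname{in}(Tz_i)=\operatorname{in}(z_i)$. Write
$$T(1+z)=(1+z)+z\big((1+m)^{\langle z,y\rangle}-1\big).$$
The second summand has value at least $1$, and its initial form is a scalar times a Laurent monomial in the $\operatorname{in}(z_i)$. Hence $T(1+z)$ has value $1$, and its initial form is algebraically independent of the $\operatorname{in}(z_i)$. So $v\circ T=v$.

*Case $\langle z,m\rangle<0$.* Write $T=T_{m^{-1}}^{-\varepsilon}\theta_m^\varepsilon$. By the first case, $v\circ T=v\circ\theta_m^\varepsilon$. This equals $v_{\tau(z),j}$, because $\theta_m^{-\varepsilon}(z)=zy^{\langle m,z\rangle}=\tau(z)$.

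*Case $\langle z,m\rangle=0$.* Both $T$ and $\tau$ fix $z$, and $v(m)=0$. If $\bar m\neq\pm\bar z$, primitivity shows that $\operatorname{in}(m)$ is nonconstant. Otherwise $m=cz^{\pm1}$ with $c\ne1$, and $\operatorname{in}(m)=-c$. In both cases $\operatorname{in}(1+m)=1+\operatorname{in}(m)\neq0$, so $T$ preserves the values of the generators. Since $Tm=m$, the field generated by the $\operatorname{in}(Tz_i)$ contains $\operatorname{in}(m)$. It therefore contains every $\operatorname{in}(z_i)$, and algebraic independence is preserved. So $v\circ T=v$.

The formula for $v(1+y)$ is immediate in the first two cases and was just checked in the third. ∎

### 4.2. Proof of Proposition 3

Let $w$ be a normalized classical identity, so $\Phi_\ell=1$. Let $I$ be admissible, and specialize the coefficients as in Lemma 2(1).

Suppose a valuation $v$ of $\mathbb F$ has been extended to $\mathbb F(x_i:i\in I)$. Put $v_t=v\circ\Phi_t$ on $\mathbb F$, and $a_i(t)=v(x_i(t))$. At step $t$, with $k=k_t$ and $y=y_k(t-1)$, relation (2) gives
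$$a_k(t)+a_k(t-1)=v\big(p^{[-\gamma_t]_+}\big)+\sum_i[-b_{ik}(t-1)]_+\,a_i(t-1)+v_{t-1}(1+y).\tag{5}$$

**Step 1: the stacks record orders of vanishing.** Define $S(v)=\varnothing$ for interior $v$, and
$$S(v_{z,j})=\{(z,1),\dots,(z,j)\}\qquad(j\ge1).$$
Take $v$ of either kind, with $S(v)\subset I$. Extend it monomially over $\mathbb F$, giving $x_i$ weight $1$ if $i\in S(v)$ and weight $0$ otherwise. For each $r\in I$ we have $v(y_r(0))=\sum_ia_i(0)b_{ir}$, so $v(p_r)=0$.

By Lemma 4, each $v_t$ is again of one of these two kinds. We claim:
$$\pi_t^{-1}S(v_t)\subset I,\quad\text{and }i\mapsto a_i(t)\text{ is the indicator function of this set.}\tag{6}$$
This holds for $t=0$. Assume it at time $t-1$. There are three possibilities.

- *$v_{t-1}$ is interior and differs from $\operatorname{ord}_{1+y}$.* Then (5) gives $a_k(t)=0$, and $v_t$ is interior.
- *$v_{t-1}=v_{z,j}$ with $j\ge1$ and $z\ne y^{\pm1}$.* Then $a_k(t-1)=0$, and (5) gives
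$$a_k(t)=j[-\langle z,y\rangle]_++\min(0,j\langle z,y\rangle)=0.$$
The stack $z$ moves intact to $\tau(z)$, and $v_t=v_{\tau(z),j}$.
- *$v_{t-1}=v_{y,j}$ with $j\in\mathbb Z$.* All vertices of weight $1$ lie in the stacks $y^{\pm1}$, so the sum in (5) vanishes. Thus $a_k(t)=1-a_k(t-1)$. If $j\ge1$, the vertex $k$ loses its weight, and the other weighted vertices become the top $j-1$ of stack $y$. If $j\le0$, it gains weight $1$ and is placed on top of the $|j|$ weighted vertices of stack $y^{-1}$. Both outcomes agree with $v_t=v_{y,j-1}$.

This proves (6).

**Step 2: the specialized $F$-polynomials are monomials.** Write the specialized variable $x_i(\ell)$ as $x^{\mathbf g_i}F_i(\mathbf y)$, where $F_i(\mathbf y)\in\mathbb C[\Lambda]$ is the $F$-polynomial evaluated at the $y_r(0)$. For every interior $v$ we have $v_\ell=v$, so (6) gives $v(F_i(\mathbf y))=0$. Thus $F_i(\mathbf y)$ has no irreducible factor, and it lies in $M$.

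**Step 3: the final cluster is the initial cluster.** We must rule out cancellation caused by the specialization. Take a toric valuation $v=v_\xi$, extended monomially by $v(x_i)=0$. On the unspecialized field $\mathbb C(x,p)$, let $\tilde v$ be the monomial valuation with $\tilde v(x_i)=0$ and $\tilde v(p_r)=v(y_r(0))$.

Every $v_t$ is toric, so $v(1+\hat y_k(t))=\min(0,v(\hat y_k(t)))$ by Lemma 4(1). The same formula holds for $\tilde v$, because $\hat y_k(t)$ is subtraction-free. By (2) and induction, the two valuations take equal values on corresponding cluster variables. Hence
$$v_\xi(F_i(\mathbf y))=\min_{a\in\operatorname{supp}F_i}v_\xi(\mathbf y^a)\qquad\text{for all }\xi.$$
The left side is linear in $\xi$ by Step 2. The right side is at most $0$, because $F_i$ has a constant term. So both sides vanish identically.

If $F_i$ had a linear term in its $r$-th variable, a choice of $\xi$ with $v_\xi(y_r(0))<0$ would contradict this. By (C2), each unspecialized $x_i(\ell)$ is therefore an initial variable. So $x_i(\ell)=x_{\sigma(i)}$ for a permutation $\sigma$ of $I$.

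**Step 4: $\sigma=\pi_\ell$ on $I$.** For $(z,j)\in I$, apply (6) to $v=v_{z,j}$. Since $v_\ell=v$,
$$\pi_\ell(i)\in S(v_{z,j})\iff\sigma(i)\in S(v_{z,j}).$$
Suppose $\sigma(i)=(z,j)$. Applying this equivalence for $j$, and also for $j-1$ if $j>1$, gives $\pi_\ell(i)=(z,j)$. ∎

### 4.3. Proof of Theorem A

Lemma 1 gives (a)⇒(b), and Proposition 3 gives (b)⇒(c).

Assume (c). By (C3) the lift is a period with $c_i(\ell)=e_{\pi_\ell(i)}$. By Lemma 2(2),
$$g_\ell(y_i(\ell))=y_{\pi_\ell(i)}(0)=y_i(\ell).$$
The exponents of these monomials include a basis of $\Lambda$, so $g_\ell=1$. Lemma 2(2) now identifies $w$ in $\mathcal G$ with the cluster identity (C4) under the substitution $Y^a\mapsto\mathbf y^a$. This is (d).

Assume (d). The substitution $Y^a\mapsto h^{\sum_i a_i}\mathbf y^a$, with $h$ a central indeterminate, turns (C4) into an equality of power series in $h$. So the corresponding word is an identity. By Lemma 1 it remains one at $h=1$. Since $\operatorname{Ad}$ factors through $\mathcal G$, (a) follows. ∎

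**Remark.** For letters $[X^\alpha]$ with primitive exponents given in binary, Theorem A decides in deterministic polynomial time whether a word is an identity. The mutated vertices and a basis form an admissible set of size at most $\ell+2n$. Each application of $\tau^{\pm1}$, and each step of the $c$-vector recursion, adds polynomially many bits. It remains only to test $c_i(\ell)=e_{\pi_\ell(i)}$.

## 5. An obstruction to derivability

The next lemma is essentially contained in [Mu] and [CL]. We derive the form we need.

**Lemma 5.** *Let $J\subset I$, and take a path in $\mathrm{Ex}(B_I)$ from the initial seed. The $c$-vectors of its steps that lie in $\mathbb Z^J$ are, in order, the $c$-vectors of a path in $\mathrm{Ex}(B_J)$ from the initial seed. The endpoint of this projected path depends only on the endpoint of the given path.*

*Proof.* Call a point of $\mathbb R^I$ general if it lies on at most one rational hyperplane. The cluster scattering diagram assigns a wall function $f_\vartheta$, a power series in commuting variables $Y_i$, to each general point $\vartheta$. We use two known properties.

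- [GHKK] A seed determines a chamber $C=\{\vartheta:\vartheta\cdot c_i\ge0\text{ for all }i\}$. Distinct seeds have chambers with disjoint interiors, and mutation crosses a facet. We have $f_\vartheta=1$ inside $C$. On the facet with inward normal $c$ of sign $\eta$, we have $f_\vartheta=1+Y^{\eta c}$.
- [Mu, proof of Theorem 1.4.1] Setting $Y_i=0$ for $i\notin J$ turns $f_\vartheta$ into the wall function for $B_J$ at $\operatorname{pr}(\vartheta)$, where $\operatorname{pr}:\mathbb R^I\to\mathbb R^J$ is the coordinate projection.

For a chamber $C'$ of $B_J$, general points of the boundary of $\operatorname{pr}^{-1}C'$ therefore have nontrivial wall functions. So a chamber of $B_I$ whose interior meets the interior of $\operatorname{pr}^{-1}C'$ is contained in $\operatorname{pr}^{-1}C'$.

The initial chamber projects to the initial chamber. Suppose $\operatorname{pr}C\subset C'$, and cross the facet of $C$ with normal $c$ at a general point $\vartheta$.

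If $c\notin\mathbb Z^J$, then $\operatorname{pr}\vartheta$ lies on no rational hyperplane. It is interior to $C'$, so the next chamber also projects into $C'$.

If $c\in\mathbb Z^J$, the wall function survives the substitution. So $\operatorname{pr}\vartheta$ lies on a facet of $C'$ with primitive inward normal $c$, and the next chamber projects into the neighbour of $C'$ across that facet.

Finally, $C'$ is determined by $C$, because $\operatorname{pr}C$ has nonempty interior. ∎

Fix any finite set $J\subset V$. Let $\mathcal R\subset\mathcal F$ be the normal subgroup of classical identities. For $w\in\mathcal R$, choose an admissible $I\supset J$. By Proposition 3 and Lemma 5, the lift of $w$ projects to a loop in $\mathrm{Ex}(B_J)$. This loop does not depend on $I$, because the $c$-vectors of the steps do not.

By Proposition 3, after reading $w$ each position in $I$ holds its initial cluster variable again. So the lift of $ww'$ is the lift of $w$ followed by the lift of $w'$. We obtain a homomorphism to the fundamental group of a graph:
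$$\omega_J:\mathcal R\to\pi_1(\mathrm{Ex}(B_J)).$$
For $c\in\mathbb Z^J$, let $\alpha(c)\in\Lambda$ denote the exponent of $\mathbf y^c$.

**Lemma 6.** *For each word $r\in\mathcal R$ there is a finite set $\Sigma(r)$ in the span of the exponents of $r$ with the following property. For every $J$ and every $u\in\mathcal F$, there is $g\in Sp(\Lambda)$ such that $\omega_J(uru^{-1})$ is freely homotopic to a closed path whose steps all have $c$-vectors satisfying $\alpha(c)\in g\Sigma(r)$.*

*Proof.* Since $ur=(uru^{-1})u$, the lifts of $u$ and $ur$ end with the same cluster variable in each position. Thus the lift of $uru^{-1}$ follows the lift of $u$, makes a closed path while reading $r$, and retraces the lift of $u$.

Write $r=\prod_t[m_t]^{\varepsilon_t}$. Let $\Sigma(r)$ consist of the exponents of all monomials
$$\theta_{m_1}^{d_1}\cdots\theta_{m_{t-1}}^{d_{t-1}}(m_t^{\pm1}),\qquad d_s\in\{-1,0,1\}.$$
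These lie in the span of the $\bar m_t$. Apply Lemma 2(2) to the lift of $ur$, and let $g$ be the linear part of the element $g_t$ reached at the end of $u$. Every $c$-vector met while reading $r$ then has its exponent in $g\Sigma(r)$. Projection keeps only some of these $c$-vectors. ∎

## 6. Proof of Theorem B

### 6.1. A winding number

Take a closed oriented surface of genus $g\ge1$ with two punctures. Its tagged triangulations have $6g$ arcs. For the matrix $B$ of such a triangulation, cluster variables correspond to tagged arcs, and $\mathrm{Ex}(B)$ is the flip graph of tagged triangulations [FST], [FT, Theorem 6.1].

We recall the construction of [FST, §9]. The *signature* of a tagged triangulation at a puncture is $+1$ if all ends there are plain, and $-1$ if all are notched. Otherwise it is $0$. In that case exactly two tagged arcs meet the puncture, and they differ only in their tag there.

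At least two distinct arcs meet each puncture, so a flip cannot change a signature from $+1$ to $-1$. If one signature is $0$, the other $6g-2$ arcs are loops at the other puncture. Its signature is then nonzero and is unchanged by any single flip. So the pair of signatures maps $\mathrm{Ex}(B)$ to the eight-cycle
$$\{-1,0,1\}^2\setminus\{(0,0)\},$$
sending edges to edges or vertices. Every closed path thus has a *winding number*.

*If some tagged arc is never flipped along a closed path, its winding number is zero.* Indeed, a tag of that arc forbids the opposite signature at its puncture, so the image misses part of the cycle.

*There is a closed path of winding number $\pm1$.* Ordinary ideal triangulations correspond to tagged triangulations with nonnegative signatures, and they are connected by flips. Choose such a path from signature $(0,1)$ to signature $(1,0)$. Changing all tags at one puncture is an automorphism of the graph, and it fixes the triangulations with signature $0$ there. The four images of our path under tag changes therefore join into the required loop.

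**Proposition 7.** *Let $y_1,\dots,y_{6g}\in P$ be multiplicatively independent, with $(\langle y_i,y_j\rangle)=B$. Suppose their exponents span a lattice of rank $d$. Let $w$ be the word of a signed mutation sequence along a closed path of nonzero winding number. If $w$ is an identity, it is not a consequence of the identities of rank less than $d$.*

*Proof.* Suppose it is. Enlarge $\Lambda$ to contain the derivation, and apply $\rho$ from §2.2. Then $w$ is a product in $\mathcal F$ of conjugates of classical identities of rank less than $d$.

Let $J=\{(y_i,1)\}$. Signed mutation preserves multiplicative independence. So no two of these vertices ever lie in equal or opposite stacks, and each stays on top of its stack. The lift of $w$ is therefore the given sequence, and $\omega_J(w)$ has nonzero winding number.

Now let $r\in\mathcal R$ have rank less than $d$. By Lemma 6, $\omega_J(uru^{-1})$ is freely homotopic to a closed path whose steps have $c$-vectors in a proper subspace $W\subset\mathbb Q^J$. By (C2), the class modulo $W$ of each $c$-vector of the seed is constant along this path. These vectors form a basis, so one class is nonzero. The corresponding arc is never flipped, and the winding number is zero.

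Since $\omega_J$ is a homomorphism, this is a contradiction. ∎

To prove the first part of Theorem B, embed $\mathbb Z^{6g}$, with the form $B$, as a saturated sublattice of some $\Lambda$. Put $y_i=X^{e_i}$. A loop of winding number $\pm1$ gives a power series identity by (C4). Proposition 7 applies with $d=6g$. The rank of this identity is exactly $6g$, since otherwise it would be a consequence of an identity of smaller rank, namely itself.

### 6.2. The explicit identity

Put $a=U_1$, $b=U_2/U_1$, $c=U_3/U_2$ and $d=U_4$. Keeping $b$ fixed, consider families
$$\mathbf s(a,c,d;\lambda,\mu)=\Big(a,\ b,\ c,\ \frac\lambda{abc},\ d,\ \frac\mu d\Big).$$
Their quiver consists of the oriented triangles $(1,2,5)$, $(2,3,6)$, $(3,4,5)$, $(4,1,6)$. This is the quiver of a square torus with sides $5,6$ and four spokes $1,2,3,4$ joining the centre to the corners.

The six monomials are multiplicatively independent, and their exponents span a nondegenerate lattice of rank $4$. Each is primitive, since it pairs to $\pm1$ with another. Define two moves.

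**Move R.** Perform $5^+,6^-$ and exchange the labels $5,6$. The word is $[d][d/\mu]^{-1}$, and the result is
$$\mathbf s(\mu a,\mu c,d/\mu;\ \lambda\mu^2,1/\mu).$$
This move flips both sides of the square. It gives a triangulation of the same shape, with the other puncture as centre. On labelled triangulations it is an involution commuting with tag changes.

**Move K.** Perform $1^+,2^+$, which gives
$$(b,\ 1/(ab),\ abc,\ \lambda/(abc),\ d,\ \mu a/d).$$
Perform $3^+,4^-$ and exchange the labels $3,4$, which gives
$$(b,\ \lambda/(ab),\ abc/\lambda,\ 1/(abc),\ d,\ \mu a/d).$$
Finally perform $2^-,1^-$. The word and the result are
$$[a][ab][abc]\,[abc/\lambda]^{-1}[ab/\lambda]^{-1}[a/\lambda]^{-1},\qquad \mathbf s(a/\lambda,c,d;\ 1/\lambda,\lambda\mu).$$
The first two flips leave the centre with valence two. The next two, with the relabelling, change its tags. The last two restore the spokes. So on labelled triangulations, K changes the tags at the centre and nothing else.

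Read the sequences RKRK and KRKR from left to right. Their words are the two sides of (1), and both end at the family
$$\mathbf s(a/\lambda,\kappa c,d/\kappa;\ 1/\lambda,1/\mu).$$
Both change the tags at both punctures, in opposite orders. So they end at the same labelled triangulation, and the first followed by the reverse of the second has winding number $\pm1$.

Let $\Phi,\Phi'$ be the classical automorphisms of the two words. By Lemma 2(1), they agree on the final family, and hence on $U_1,\dots,U_4$. Both fix the monomials orthogonal to all the $U_i$. So they agree on a subgroup of finite index in $M$.

For every $z\in M$, the ratio $\Phi(z)/\Phi'(z)$ is therefore a root of unity. It is also a power series in the $U_i$ with constant term $1$, so it equals $1$. Theorem A now proves (1). Proposition 7, applied with rank $4$, completes the proof of Theorem B. ∎

## 7. Proof of Theorem C

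Put $m_i=-w_i$, so that $s_i^\pm=\operatorname{Ad}[m_i^{\pm1}]$. The exponents $e_i=\bar m_i$ satisfy $\langle e_i,e_{i+1}\rangle=1$.

### 7.1. Two sites

Write $t_0=s_1^-$, $t_1=s_2^+$, $t_2=s_1^+$, $t_3=s_2^-$, with indices modulo $4$. Volkov's six relations [Vo] are
$$t_it_{i+2}=t_{i+2}t_i,\qquad t_it_{i-1}t_{i+1}t_i=t_{i-1}t_it_{i+1}.$$
They hold in $\Gamma_2$, being consequences of the commutation and pentagon identities. Let $\widetilde\Gamma$ be the abstract group they define.

Put $\Delta_i=t_it_{i+1}t_{i+2}t_{i+3}t_i$. Then
$$\Delta_0=(t_0t_1t_2)t_3t_0=t_1t_2(t_0t_3t_1t_0)=t_1t_2t_3t_0t_1=\Delta_1.$$
By cyclic symmetry all the $\Delta_i$ equal one element $\Delta$. Since $t_i\Delta_{i+1}=\Delta_it_{i+1}$, we get $\Delta^{-1}t_i\Delta=t_{i+1}$. Thus $\Delta^4$ is central.

With $b_1=t_0t_2$ and $b_2=t_1t_3$, the seven-term relations give $\Delta=b_1b_2b_1=b_2b_1b_2$. Hence $\Delta^4=(b_1b_2)^6$. In $\Gamma_2$ we have $b_i=\theta_{m_i}$, so $\Delta$ acts by $m_1\mapsto m_2\mapsto m_1^{-1}$. Therefore $\Delta^4=1$ in $\Gamma_2$.

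In $\widetilde\Gamma/\langle\Delta^4\rangle$ put
$$\mathsf I=\Delta^{-1},\qquad \mathsf P=\Delta t_2^{-1},\qquad \mathsf C=\mathsf P^{-1}\mathsf I\,\mathsf P^{-1}=b_1\Delta.$$
These elements generate the group. We compute $\mathsf P^{-5}=\Delta_2\Delta^{-5}=1$ and $\mathsf C^3=b_1b_2b_1\Delta^3=1$. Also $\Delta^2$ commutes with $b_1$. Thus
$$\mathsf I^4=\mathsf C^3=[\mathsf C,\mathsf I^2]=\mathsf P^5=1,\qquad \mathsf{PCP}=\mathsf I.\tag{7}$$

The classical images of $\mathsf I,\mathsf C,\mathsf P$ send $(x,y)=(m_1,m_2)$ to
$$(1/y,\ x),\qquad (y/x,\ 1/x),\qquad (y,\ (1+y)/x).$$
By [Bl, Theorem 2], the relations (7) present the group generated by these three birational maps. Passing from maps to field automorphisms reverses products, but (7) is invariant under reversal. So the composite
$$\widetilde\Gamma/\langle\Delta^4\rangle\twoheadrightarrow\Gamma_2\to\operatorname{Aut}\mathbb F$$
is injective, and the first arrow is an isomorphism.

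### 7.2. Three or more sites

Suppose a finitely presented subgroup of $G$ contains $s_1^\pm,s_2^\pm,s_3^\pm$. Choose a finite presentation whose generators include these six, and express the other generators as words in $\mathcal F$. The relators become words $r_1,\dots,r_k\in\mathcal R$. Their normal closure in $\mathcal F$ contains every identity in the six letters $[m_i^{\pm1}]$, $i\le3$.

The vector $\delta=e_1+e_3$ is orthogonal to $e_1,e_2,e_3$. The element $\phi=\theta_{m_1}\theta_{m_3}^{-1}$ fixes $\delta$ and sends $e_2$ to $e_2-\delta$. It is represented by the word
$$H=[m_1][m_1^{-1}]\big([m_3][m_3^{-1}]\big)^{-1}.$$
For $d\ge1$ put $z_d=\phi^d(m_2)$ and $u_d=H^d[m_2]H^{-d}$. Then $\operatorname{Ad}u_d=\operatorname{Ad}[z_d]$ and $\langle m_2,z_d\rangle=0$. So
$$W_d=[m_2]\,u_d\,[m_2]^{-1}u_d^{-1}$$
is an identity in the six letters.

Let $J=\{(m_2,1),(z_d,1)\}$. Then $B_J=0$, and $\mathrm{Ex}(B_J)$ is a square whose edges have the signed basis vectors of $\mathbb Z^J$ as $c$-vectors.

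By the rules of §3, reading $[m][m^{-1}]$ mutates one vertex twice and moves each $(z,j)$ to $(\theta_m^{-1}z,j)$. The rules commute with $\mathrm{Aff}$. So reading $u_d$ has the same effect as reading $[z_d]$, up to backtracking. Hence $\omega_J(W_d)$ goes once around the square.

It follows that $\omega_J(ur_ju^{-1})\ne1$ for some $j$ and some $u\in\mathcal F$. A noncontractible closed path in the square uses every edge. By Lemma 6 there is $g\in Sp(\Lambda)$ with
$$e_2,\ e_2-d\delta\in g\Sigma(r_j).$$
The bivector $e_2\wedge(e_2-d\delta)=-d\,e_2\wedge\delta$ has divisibility exactly $d$ in $\bigwedge^2\Lambda$, and $g$ preserves divisibility. But the finite sets $\Sigma(r_1),\dots,\Sigma(r_k)$ do not depend on $d$, and their pairs of elements give only finitely many bivectors. This is impossible for large $d$. ∎

## References

- [Bl] J. Blanc, *Symplectic birational transformations of the plane*, Osaka J. Math. 50 (2013), 573–590.
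- [CL] P. Cao, F. Li, *The enough $g$-pairs property and denominator vectors of cluster algebras*, arXiv:1803.05281.
- [dJ] R. de Jeu, *Describing all multivariable functional equations of dilogarithms*, arXiv:2007.11014.
- [DWZ] H. Derksen, J. Weyman, A. Zelevinsky, *Quivers with potentials and their representations II*, J. Amer. Math. Soc. 23 (2010).
- [FG] V. Fock, A. Goncharov, *The quantum dilogarithm and representations of quantum cluster varieties*, Invent. Math. 175 (2009).
- [FK] L. Faddeev, R. Kashaev, *Quantum dilogarithm*, Mod. Phys. Lett. A9 (1994), 427.
- [FST] S. Fomin, M. Shapiro, D. Thurston, *Cluster algebras and triangulated surfaces I*, Acta Math. 201 (2008).
- [FT] S. Fomin, D. Thurston, *Cluster algebras and triangulated surfaces II*, Mem. Amer. Math. Soc. 255 (2018).
- [FV] L. Faddeev, A. Yu. Volkov, *Abelian current algebra and the Virasoro algebra on the lattice*, Phys. Lett. B315 (1993), 311.
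- [FZ] S. Fomin, A. Zelevinsky, *Cluster algebras IV: coefficients*, Compos. Math. 143 (2007).
- [GHK] M. Gross, P. Hacking, S. Keel, *Birational geometry of cluster algebras*, Algebr. Geom. 2 (2015).
- [GHKK] M. Gross, P. Hacking, S. Keel, M. Kontsevich, *Canonical bases for cluster algebras*, J. Amer. Math. Soc. 31 (2018).
- [Ke] B. Keller, *On cluster theory and quantum dilogarithm identities*, arXiv:1102.4148.
- [KN] R. Kashaev, T. Nakanishi, *Classical and quantum dilogarithm identities*, SIGMA 7 (2011), 102.
- [KY] H. K. Kim, M. Yamazaki, *Comments on exchange graphs in cluster algebras*, arXiv:1612.00145.
- [LS] H.-Y. Lin, E. Shinder, *Motivic invariants of birational maps*, Ann. of Math. 199 (2024).
- [Mu] G. Muller, *The existence of a maximal green sequence is not invariant under quiver mutation*, arXiv:1503.04675.
- [N1] T. Nakanishi, *Synchronicity phenomenon in cluster patterns*, J. London Math. Soc. 103 (2021).
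- [N2] T. Nakanishi, *Dilogarithm identities in cluster scattering diagrams*, arXiv:2111.09555.
- [N3] T. Nakanishi, *Pentagon relation in quantum cluster scattering diagrams*, arXiv:2202.01588.
- [Us] A. Usnich, *Symplectic automorphisms of $\mathbb{CP}^2$ and the Thompson group $T$*, arXiv:math/0611604.
- [Vo] A. Yu. Volkov, *Beyond the 'pentagon identity'*, arXiv preprint (March 1996); Lett. Math. Phys. 39 (1997).
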